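\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{\mathrm t_{\mathrm{mix}}}
\newcommand{\Sh}{\mathsf S}
\newcommand{\MI}{\mathsf I}
\newcommand{\eps}{\varepsilon}

\title{Cutoff at the entropic time for the transvection walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Start from the $n\times n$ identity matrix and repeatedly add a random row to another one, modulo $2$. The mixing time of this walk was known to lie between the orders $n^2/\log n$ and $n^2\log n$. We prove that there is a cutoff at time $n^2/\log_2 n$, which is asymptotically the diameter of the group. More generally, on $\SL_n(\F_p)$ with $p=n^{o(1)}$, we determine the distance to equilibrium at times $n^{2-o(1)}$ from every initialization. The proof uses neither curvature nor a local Poincar\'e inequality. It rests on a sharp lower bound on entropy production, obtained by transporting a large commutative noise backwards along the dynamics.
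\end{abstract}

\tableofcontents

\section{Introduction}

The transport approach of Pedrotti and Salez \cite{PS25}, and its extension in \cite{PS26}, explain the cutoff phenomenon for processes whose law satisfies a good Poincar\'e inequality at all times, as happens under suitable curvature assumptions. Random walks on rapidly expanding groups are expected to exhibit cutoff for a different reason: their entropy should grow at a constant rate until it saturates, at the so-called \emph{entropic time}. This has been confirmed for random graphs \cite{LS10,BCS19} and for graphs with nearly optimal expansion \cite{LP16,Oza20,Alt26}, but it is hard to verify for a prescribed set of generators. We do so here for the special linear group, generated by elementary row operations. Throughout, $p$ is a prime, $\F=\F_p$, and $\pi$ is the uniform law on $G=\SL_n(\F)$.

\subsection{The transvection walk}

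The \emph{generators} of $G$ are the matrices $\Id\pm e_ie_j^\top$ with $i\ne j$. Let $\xi_1,\xi_2,\ldots$ be independent uniformly chosen generators. The \emph{transvection walk} with initialization $\mu_0$ is
\begin{equation}
X_0\sim\mu_0,\qquad X_{t}=\xi_{t}X_{t-1}.
\end{equation}
Thus each step adds a row to another one, or subtracts it. We write $\mu_t$ for the law of $X_t$ and $\TV$ for the total-variation distance, and we set
\[
\tmix(\mu_0,\eps):=\min\{t\ge0\colon \TV(\mu_t,\pi)\le\eps\}.
\]
All Dirac initializations give the same value, which we denote by $\tmix(\eps)$.

This chain is an instance of the product replacement algorithm, and its study goes back to Diaconis and Saloff-Coste \cite{DS96}. Let us review the case $p=2$. Kassabov \cite{Kas05} showed that the spectral gap has order $1/n$, which gives $\tmix=O(n^3)$. Ben-Hamou \cite{BH25} improved this to $O(n^2\log n)$ by means of a log-Sobolev inequality, and that approach is developed for general $p$ in \cite{BO26}. As far as we know, this is the best upper bound to date. In the other direction, a counting argument gives a lower bound of order $n^2/\log n$, and the diameter of the Cayley graph is asymptotic to $n^2/\log_2n$ \cite{AHM07,Chr14}. The product condition therefore holds, and predicts a cutoff. A cutoff is known for a single column \cite{BP18}, and for boundedly many columns \cite{PTZ20}. For the whole matrix, even the order of the mixing time was open.

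\subsection{The entropic time}

The \emph{information content} and the \emph{relative entropy} at time $t$ are
\[
\iota_t:=\log\frac{\mu_t(X_t)}{\pi(X_t)},\qquad H_t:=H(\mu_t\,|\,\pi)=\E[\iota_t].
\]
From a Dirac mass, $\iota_0=\log|G|\sim n^2\log p$. The choice of a generator carries an entropy close to $2\log n$. However, among $o(n)$ consecutive generators, most commute with all the others, so their order is forgotten. As a result, each step lowers the information content by at most about $\log n$ (Lemma \ref{lm:count}), and the walk cannot mix before time $(1-o(1))\iota_0/\log n$. The question is whether any other relation in $G$, of any length, causes a comparable loss of entropy before equilibrium.

\subsection{Main results}

Our first result answers this in the negative. We set $\gamma:=10^{-7}$; no exponent in this paper has been optimized. The letter $C$ denotes absolute constants, which may change from line to line.

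\begin{theorem}[Cutoff for the transvection walk]\label{th:main}
Fix $\eps\in(0,1)$. For all large enough $n$ and all primes $p\le n^\gamma$,
\[
\left|\frac{\log n}{n^2\log p}\,\tmix(\eps)-1\right|\le\frac C\eps\,\frac{\log(p\log n)}{\log n}.
\]
In particular, if $p=n^{o(1)}$, a cutoff occurs at time $n^2\log p/\log n$.
\end{theorem}

For $p=2$, the mixing time is thus asymptotic to the diameter. Blind row operations produce a uniform matrix as fast, to first order, as optimally chosen ones produce a worst-case matrix. The method also applies to arbitrary initial laws, and shows that only their information content matters.

\begin{theorem}[Arbitrary initialization]\label{th:init}
Let $p$, $t$ and $\mu_0$ depend on $n$, with $p=n^{o(1)}$ and $t\ge n^{2-o(1)}$. Then, for every fixed $\delta\in(0,1)$,
\[
\P\big(\iota_0>(1+\delta)t\log n\big)-o(1)\ \le\ \TV(\mu_t,\pi)\ \le\ \P\big(\iota_0>(1-\delta)t\log n\big)+o(1).
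\]
\end{theorem}

Suppose that $G$ acts transitively on a set $\Omega$, and let $\mu_0$ be uniform on the stabilizer of a point. Then $\iota_0=\log|\Omega|$, and $\TV(\mu_t,\pi)$ is the distance to equilibrium of the induced walk on $\Omega$ started from that point. This gives the following.

\begin{corollary}[Cutoff on large quotients]
If $p=n^{o(1)}$ and $\log|\Omega|\ge n^{2-o(1)}$, the induced walk on $\Omega$ has a cutoff at time $\log|\Omega|/\log n$, from every starting point.
\end{corollary}

For example, when $n^{1-o(1)}\le k<n$, the walk formed by the first $k$ columns has a cutoff at time $nk\log p/\log n$. This is the product replacement chain on generating $n$-tuples of $\F^k$.

\begin{remark}[Scope]
Our Cayley graphs have diverging degrees, and the proof does not cover fixed $n$ with $p\to\infty$. Peres' conjecture on transitive expanders of bounded degree (see \cite{LP16}) is therefore not settled here.
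\end{remark}

The main ingredient is the following estimate. It says that, after a short delay, entropy is produced at the largest possible rate for as long as the information content is not small compared to $\log|G|$.

\begin{theorem}[Entropy production inequality]\label{th:EP}
Let $n$ be large enough, let $a$ be an integer such that
\begin{equation}\label{eq:a}
p\log n\le a\le n^{1/1000},
\end{equation}
and set $\tau:=\lceil44n\log a\rceil$ and $\theta:=n^2\log p/a$. For every $\mu_0$ and every $T\ge0$,
\[
H_0-H_{T+\tau}\ \ge\ (\log n-204\log a)\sum_{t=0}^{T-1}\left(\P(\iota_t>\theta)-\frac Ca\right).
\]
\end{theorem}

Here is the idea. Apply to $X_{t+\tau}$ a fictitious noise made of $M\gg\tau$ commuting generators. By commutativity, it creates at most $M$ times the entropy of one true step. Now move this noise back to time $t$, by conjugating it with the last $\tau$ steps. This costs only the entropy produced during those steps, which is negligible in comparison. The conjugated generators act on many rows at once, at locations independent of $X_t$. We show that such a noise can be decoded from the perturbed matrix whenever $\iota_t$ is large, so that it creates about $M\log n$ of entropy.

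\section{Proofs}

We always assume that $n$ is large and that $a$ satisfies \eqref{eq:a}, so that $a$ is large too. Besides $\tau$ and $\theta$, we use
\[
w:=a^{10},\qquad W:=a^{50},\qquad r:=\lfloor n/a^{100}\rfloor,\qquad \kappa_t:=H_t-H_{t+1}\ge0 .
\]
Shannon entropy and mutual information are denoted by $\Sh$ and $\MI$. The \emph{weight} of a vector is the size of its support. Permutations act on vectors by permuting coordinates, and are identified with permutation matrices.

\subsection{Transporting a noise}

For independent random elements $X,Z$ of a finite group, define the \emph{gain}
\[
g_X(Z):=\Sh(ZX)-\Sh(X)=\MI(Z;ZX).
\]
If $V$ is a subgroup, $g_X(V)$ is the gain of a uniform element of $V$. The gain is concave in the law of $Z$. Conditioning $X$ or $Z$ on a variable $B$ changes it by at most $\Sh(B)$ on average, since $|\MI(Z;ZX\mid B)-\MI(Z;ZX)|\le\Sh(B)$. Moreover,
\begin{equation}\label{eq:sub}
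g_X(Z')\le g_X(ZZ')\le g_X(Z)+g_X(Z')
\end{equation}
whenever $X,Z,Z'$ are independent and the law of $Z$ is invariant under conjugation by every value of $Z'$. Indeed, $g_X(ZZ')-g_X(Z')=\MI(Z;ZZ'X)$, and this lies between $0$ and $\MI(Z;ZZ'X\mid Z')=g_X(Z)$. This is a form of the Kaimanovich--Vershik inequality \cite{KV83}. In particular, $g_X$ is monotone and subadditive on the subgroups of any abelian subgroup.

We average over a uniform permutation $\sigma$ of $\{1,\ldots,n\}$, and set
\[
\bar g_t(Z):=\E_\sigma\big[g_{X_t}(\sigma Z\sigma^{-1})\big].
\]
This quantity inherits the above properties, and is unchanged when $Z$ is conjugated by a fixed permutation. Let $\Gamma$ be distributed as $\xi_\tau\cdots\xi_1$.

\begin{lemma}[Transport]\label{lm:transport}
For every random element $Z$ of $G$ and every $t\ge0$,
\[
\E_\Gamma\big[\bar g_t(\Gamma^{-1}Z\Gamma)\big]\le\bar g_{t+\tau}(Z)+H_t-H_{t+\tau},
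\]
where the gain on the left is computed for fixed $\Gamma$.
\end{lemma}
\begin{proof}
Take $X_t,\Gamma,Z$ independent. Conditioning reduces entropy, so
\[
\Sh(X_{t+\tau})+g_{X_{t+\tau}}(Z)=\Sh(Z\Gamma X_t)\ge\Sh(Z\Gamma X_t\mid\Gamma)=\Sh(X_t)+\E_\Gamma\big[g_{X_t}(\Gamma^{-1}Z\Gamma)\big].
\]
Apply this to $\sigma Z\sigma^{-1}$, use that $\sigma\Gamma\sigma^{-1}$ has the law of $\Gamma$, and average over $\sigma$.
\end{proof}

Let $\mathcal I:=\{1,\ldots,r\}$ and $\mathcal J:=\{r+1,\ldots,2r\}$. Our noises will belong to the abelian subgroup of matrices $Z=\Id+\sum_{i\in\mathcal I,j\in\mathcal J}c_{ij}e_ie_j^\top$. For these,
\begin{equation}\label{eq:conj}
\Gamma^{-1}Z\Gamma=\Id+\sum_{i\in\mathcal I,j\in\mathcal J}c_{ij}u_iz_j^\top,\qquad u_i:=\Gamma^{-1}e_i,\quad z_j:=\Gamma^\top e_j .
\end{equation}
Call an index of $\mathcal I\cup\mathcal J$ \emph{good} if its vector has weight in $[w,W]$, and its support is disjoint from those of the other $2r-1$ vectors.

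\begin{lemma}[Shape of the transported noise]\label{lm:shape}
Each index is good with probability at least $1-2/a$.
\end{lemma}
\begin{proof}
The matrices $\Gamma^{-1}$ and $\Gamma^\top$ have the law of $\Gamma$. Hence the weight of any of their rows or columns is distributed as that of $\Gamma e_1$. Grow a set from $\{1\}$ by adding $i$ whenever a generator $\Id\pm e_ie_j^\top$ occurs with $j$ in the set, and let $K_t$ be its size. This set contains the support of $\xi_t\cdots\xi_1e_1$. The two are equal until a generator occurs with both indices in the set.

The size jumps from $k$ to $k+1$ with probability $\frac{k(n-k)}{n(n-1)}$. This is at most $k/n$, and at least $k/(2n)$ if $k\le n/2$. Therefore each step multiplies $\E[K_t]$, $\E[K_t(K_t+1)]$ and $\E[K_t^{-1}\mathbf 1_{K_t\le n/2}]$ by at most $1+\frac1n$, $1+\frac2n$ and $1-\frac1{4n}$, respectively. It follows that
\[
\P(K_\tau>W)\le2a^{-6},\qquad \E[K_\tau^2]\le4a^{88},\qquad \P(K_\tau<w)\le we^{-\tau/(4n)}\le1/a.
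\]
A generator with both indices in the set occurs by time $\tau$ with probability at most $4\tau a^{88}/n^2$.

Finally, consider two distinct indices. Their vectors are columns of two matrices from $\{\Gamma^{-1},\Gamma^\top\}$. By permutation symmetry, the probability that the supports meet is at most $\frac1{n(n-1)}\sum_l\E[R_lR'_l]$, where $R_l,R_l'$ are the weights of row $l$ in these matrices. By Cauchy--Schwarz, this is at most $4a^{88}/(n-1)$. A union bound over the other $2r-1$ indices concludes the proof.
\end{proof}

\subsection{The entropy production inequality}

Set $d:=n/a^4$ and $m:=a^{103}$. We need two estimates which do not involve the dynamics.

Let $Y$ be a random $n'\times n$ matrix of rank $n'$, with law $\nu$, where $n'\ge n-n/W$. Let $u\in\F^{n'}$ be an independent uniform rearrangement of a fixed vector with weight in $[w,W]$. Let $N$ be its number of zero entries, so that $n-N\le2n/W$. The vectors $z\in\F^{n'}$ that vanish on the support of $u$ form a copy of $\F^N$, which acts freely on matrices of rank $n'$ by $y\mapsto y+uz^\top y$. Write $\mathcal O(y,u)$ for the orbit of $y$. Call the pair $(y,u)$ \emph{thin} if
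\[
\nu\big(y\mid\mathcal O(y,u)\big)>e^dp^{-N}.
\]

\begin{lemma}[Large information forces thin orbits]\label{lm:thin}
Let $\mathcal T:=\{y\colon\nu(y)>e^{\theta/2}p^{-nn'}\}$. The probability that $Y\in\mathcal T$ and $(Y,u)$ is not thin is at most $1/a$.
\end{lemma}
\begin{proof}
Call a pair \emph{bad} if it belongs to this event, and suppose that the probability exceeds $1/a$. Let $K:=4a^2n$, and let $u^{1},\ldots,u^{K}$ be independent copies of $u$. We run a chain from $Y_0\sim\nu$. At step $k$, draw $Y'$ from $\nu(\cdot\mid\mathcal O(Y_{k-1},u^{k}))$. The step is \emph{accepted}, and $Y_k:=Y'$, if both $(Y_{k-1},u^{k})$ and $(Y',u^{k})$ are bad. Otherwise $Y_k:=Y_{k-1}$.

This chain is reversible for $\nu$. By Cauchy--Schwarz, each step is accepted with probability at least $a^{-2}$. The set $S$ of accepted steps thus has expected size at least $4n$, whence
\begin{equation}\label{eq:acc}
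\P(|S|\ge2n)\ge1/(2a^2).
\end{equation}

Next, put $b:=n/(8a)$, and let $V\subset\F^{n'}$ be a subspace of codimension at least $b$. There is a set $B$ of $\lceil b\rceil$ coordinates with $V\cap\F^B=\{0\}$. Given the entries of $u$ outside $B$, at most one arrangement of the others puts $u$ in $V$. If the support of $u$ meets $B$, there are at least $b$ equally likely arrangements, because $W<b$. Hence
\[
\P(u\in V)\le e^{-wb/n}+1/b\le a^{-5}.
\]
Among any $2n$ vectors, at least $n$ lie in the span of their predecessors. So the probability that some $2n$ of the $u^k$ span a subspace of codimension at least $b$ is at most
\[
\binom K{2n}4^na^{-5n}\le(16e^2/a)^n.
\]

Fix $Y_0$, fix $u^1,\ldots,u^K$ outside this last event, and fix a set $S_0$ of at least $2n$ steps. An accepted step moves within $Y_{k-1}+u^k\otimes\F^n$, and reaches any given point with probability at most $e^dp^{-N}$. Compare with independent uniform increments in the spaces $u^k\otimes\F^n$, $k\in S_0$, whose sum is uniform on a set of size at least $p^{n(n'-b)}$. We get, for all $y$,
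\[
\P(S=S_0,\,Y_K=y)\le(e^dp^{n-N})^Kp^{-n(n'-b)}.
\]
Now $Y_K\in\mathcal T$ whenever $S\neq\emptyset$, and $|\mathcal T|\le e^{-\theta/2}p^{nn'}$. Summing over $y$ and $S_0$ gives
\[
\P(|S|\ge2n)\le(16e^2/a)^n+(2e^dp^{2n/W})^Kp^{nb}e^{-\theta/2}\le(16e^2/a)^n+e^{-\theta/4}.
\]
Here we used $p^{nb}=e^{\theta/8}$ and $(2e^dp^{2n/W})^K\le e^{12n^2/a^2}\le e^{\theta/8}$. This contradicts \eqref{eq:acc}.
\end{proof}

Let $\mathcal L$ be the law, in $\F$, of the sum of a Poisson$(m/r)$ number of independent uniform signs. It gives mass between $\frac mre^{-m/r}$ and $\frac mr$ to $\F\setminus\{0\}$. Its entropy is therefore at least
\[
h:=\frac mr(\log n-204\log a).
\]

\begin{lemma}[Decoding]\label{lm:decode}
Let $n/2\le N\le n$ and $k\le r$. Fix $z_1,\ldots,z_k\in\F^N$ with disjoint supports and weights in $[w,W]$. Let $x\in\F^N$ have an arbitrary law $\rho$, let $c\sim\mathcal L^{\otimes k}$, and let $\sigma$ be a uniform permutation, all independent. Then $y:=x+\sigma\sum_jc_jz_j$ satisfies
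\[
\MI(c;y\mid\sigma)\ge kh\,\P\big(\rho(x)>e^dp^{-N}\big)-C\log n .
\]
\end{lemma}
\begin{proof}
Put $\ell:=n/a^6$, and call $\eta\in\F^N$ \emph{exceptional} if more than $N-\ell$ of its entries are equal. There are at most $p(np)^{\ell+1}\le e^{d/2}$ such vectors. We claim that if $\eta$ is not exceptional and $z$ has weight $q\le\ell/4$, then
\begin{equation}\label{eq:bias}
\left|\E\, e^{2\pi\mathrm i\langle\eta,\sigma z\rangle/p}\right|\le e^{-2q/a^8}.
\end{equation}
Pair each coordinate $i$ in the support of $z$ with a distinct coordinate $i'$ outside it. Swapping each pair independently with probability $1/2$ preserves the law of $\sigma$. Averaging over these swaps yields a factor of modulus at most $\cos(\pi/p)\le1-4/p^2$ for each pair with $\eta_{\sigma(i)}\ne\eta_{\sigma(i')}$. Given the images of the previous pairs, this event has probability at least $(\ell-2q)/N\ge\ell/(2n)$. The left side of \eqref{eq:bias} is thus at most $(1-2\ell/(np^2))^q$, and the claim follows because $p\le a$.

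Let $\lambda:=\lceil\log(p^N\rho(x))\rceil$ if $\rho(x)>e^dp^{-N}$, and $\lambda:=0$ otherwise. This variable takes at most $n^2$ values, so conditioning on it costs at most $2\log n$. Given a value $\lambda\neq0$, the vector $x$ lies in a set $\Lambda$ of size at most $e^{-d}p^N$, with point probabilities at most $e/|\Lambda|$. For $z$ as above, Fourier inversion, Parseval's identity and \eqref{eq:bias} give
\[
\P(x+\sigma z\in\Lambda\mid\lambda)\le\frac{e}{|\Lambda|p^N}\sum_\eta|\widehat{\mathbf 1}_\Lambda(\eta)|^2\left|\E\, e^{2\pi\mathrm i\langle\eta,\sigma z\rangle/p}\right|\le e\left(e^{-d/2}+e^{-2q/a^8}\right).
\]
To recover $c$, look for a vector $c'$ of weight at most $2m$ such that $y-\sigma\sum_jc_j'z_j\in\Lambda$. The true $c$ qualifies except with probability at most $e^{-m/3}$. At most $(np)^l$ vectors $c'$ differ from $c$ in exactly $l$ places. For $1\le l\le4m$, the vector $\sum_j(c_j-c_j')z_j$ then has weight between $lw$ and $4mW\le\ell/4$. Decoding thus fails with probability at most
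\[
e^{-m/3}+e\sum_{l=1}^{4m}(np)^l\left(e^{-d/2}+e^{-2la^2}\right)\le n^{-2}.
\]
By Fano's inequality, the mutual information given this value of $\lambda$ is at least $\Sh(c)-1\ge kh-1$. It remains to average over $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:EP}]
Let $Z=\Id+\sum_{i\in\mathcal I,j\in\mathcal J}c_{ij}e_ie_j^\top$ with independent $c_{ij}\sim\mathcal L$, and put $M:=mr$. Equivalently, $Z$ is the product of a Poisson$(M)$ number of independent generators, each uniform among those indexed by $\mathcal I\times\mathcal J$. Conjugating one of them by a uniform permutation gives a uniform generator. By concavity, its averaged gain at time $t+\tau$ is at most $g_{X_{t+\tau}}(\xi_{t+\tau+1})=\kappa_{t+\tau}$. These generators commute, so conditioning on their number and using \eqref{eq:sub} yields
\begin{equation}\label{eq:up}
\bar g_{t+\tau}(Z)\le M\kappa_{t+\tau}+C\log n.
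\end{equation}

Now fix $\Gamma$. Let $k'$ and $k$ be the numbers of good indices in $\mathcal I$ and $\mathcal J$. Let $Z'$ be obtained from \eqref{eq:conj} by keeping only the terms whose two indices are good. All terms commute, and the rows $c_{i\cdot}$ of retained coefficients are independent and determined by $Z'$. Hence, by \eqref{eq:sub},
\[
\bar g_t(\Gamma^{-1}Z\Gamma)\ge\bar g_t(Z')\ge\sum_{i\text{ good}}\MI\big(c_{i\cdot}\,;\sigma Z'\sigma^{-1}X_t\mid\sigma\big).
\]
Fix a good $i\in\mathcal I$. Let $R$ be the union of the supports of $\sigma u_{i'}$ over the other good $i'\in\mathcal I$, so that $|R|\le rW\le n/W$. Let $Y$ be $X_t$ with the rows in $R$ deleted. Deleting the same rows from $\sigma Z'\sigma^{-1}X_t$ leaves
\[
Y+(\sigma u_i)\Big(\sum_{j\text{ good}}c_{ij}\,\sigma z_j\Big)^{\!\top}Y .
\]
Given $R$, the vector $\sigma u_i$ is uniformly rearranged outside $R$, independently of $Y$. Moreover $\iota_t>\theta$ implies $Y\in\mathcal T$, because $\nu(Y)\ge\mu_t(X_t)$ and $n|R|\log p\le\theta/2$. By Lemma \ref{lm:thin}, the pair $(Y,\sigma u_i)$ is thin with probability at least $\P(\iota_t>\theta)-1/a$.

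Condition further on $\sigma u_i$ and on the orbit $\mathcal O(Y,\sigma u_i)$, which the noise does not change, and identify this orbit with $\F^N$. The vectors $\sigma z_j$ are then jointly and uniformly rearranged on the $N$ remaining coordinates, independently of $Y$. Lemma \ref{lm:decode} therefore bounds the $i$-th term of the above sum from below by
\[
kh\big(\P(\iota_t>\theta)-1/a\big)-C\log n.
\]
By Lemma \ref{lm:shape}, $(1-4/a)r^2\le\E[kk']\le r^2$. Combining this with Lemma \ref{lm:transport} and \eqref{eq:up}, and absorbing the error $Cr\log n=CM\log n/m$, we obtain
\[
M(\log n-204\log a)\big(\P(\iota_t>\theta)-C/a\big)\le M\kappa_{t+\tau}+H_t-H_{t+\tau}.
\]
The sum of the right side over $t<T$ is at most $(M+\tau)(H_0-H_{T+\tau})$. Since $\tau\le M/a$, the theorem follows.
\end{proof}

\subsection{The last stretch}

Theorem \ref{th:EP} says nothing once the information content is below $\theta$. From there, the spectral gap or the log-Sobolev inequality would still require at least order $n^2$ steps, which is too many. In this section we use Lemma \ref{lm:transport} again to prove the following.

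\begin{lemma}[Fast mixing from moderate information]\label{lm:last}
If $\mu_0\le\exp(n^2/a^{301})\,\pi$, then $\TV(\mu_t,\pi)\le Ca^{-1/4}$ for all $t\ge n^2\log n/\sqrt a$.
\end{lemma}

We use Kassabov's theorem \cite{Kas05}: for $n\ge3$, in a unitary representation of $\SL_n(\mathbb Z)$ without non-zero invariant vectors, every unit vector is moved by at least $(42\sqrt n+860)^{-1}$ by some matrix $\Id\pm e_ie_j^\top$. The symmetrization in the next proof is in the spirit of \cite{PZ02}.

\begin{lemma}[Comparison with one step]\label{lm:comp}
We have $\TV(\mu_t,\pi)^2\le Cn\kappa_t$. Moreover, if every element of a subgroup $V$ is a product of at most $\Delta$ generators, then
\[
\bar g_t(V)\le32(2+\log|V|)\Delta^2\kappa_t.
\]
\end{lemma}
\begin{proof}
Let $\phi:=\sqrt{\mu_t}\in\ell^2(G)$, on which $G$ acts by left translation. The quantity $|x|:=(\E_\sigma\|\sigma x\sigma^{-1}\phi-\phi\|^2)^{1/2}$ is subadditive in $x\in G$. Relative entropy dominates squared Hellinger distance, so for a uniform generator $\xi$,
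\[
\kappa_t=\E\,H(\xi\mu_t\,|\,\mu_{t+1})\ge\E\|\xi\phi-\sqrt{\mu_{t+1}}\|^2.
\]
Fixing the sign of $\xi$ at most doubles the last expectation. By the triangle inequality, $|x|\le2\sqrt{2\kappa_t}$ when $x$ is a product of two generators. Every generator is a commutator of two others, so $|x|^2\le32\kappa_t$ for each generator $x$.

Let $\phi_0$ be the component of $\phi$ orthogonal to constants. Apply Kassabov's theorem to the vector $(\phi_0)_\sigma$ in the direct sum, over $\sigma$, of the twisted actions on mean-zero functions. This gives $\|\phi_0\|^2\le Cn\kappa_t$. The first claim follows, as $\TV(\mu_t,\pi)^2\le1-\langle\phi,\sqrt\pi\rangle^2=\|\phi_0\|^2$.

For the second claim, let $f$ be the density of $X_t$ within a coset of $V$, with respect to the uniform law on that coset. Note that $f\le|V|$. Use the elementary inequality $f\log f-f+1\le(2+\log_+f)(\sqrt f-1)^2$, together with $\E(\sqrt f-1)^2\le2\,\mathrm{Var}\sqrt f$ under the uniform law. Averaging over cosets gives
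\[
g_{X_t}(V)\le(2+\log|V|)\,\frac1{|V|}\sum_{v\in V}\|v\phi-\phi\|^2.
\]
Apply this to $\sigma V\sigma^{-1}$ and average over $\sigma$.
\end{proof}

For disjoint sets $L,L'\subset\{1,\ldots,n\}$, we identify $\F^L\otimes\F^{L'}$ with an abelian subgroup of $G$, through $y\mapsto\Id+y$. In the next two lemmas, $L$ and $L'$ partition $\{1,\ldots,n\}$, their sizes differ by at most one, and $U:=\F^L\otimes\F^{L'}$.

Put $s:=\lfloor n/a^{150}\rfloor$. Call a subspace \emph{spread} if it contains $2s$ coordinate vectors, and no non-zero vector of weight at most $2s$ is orthogonal to it.

\begin{lemma}[Spread subspaces detect small entropy]\label{lm:spread}
Let $A\subset\F^L$ and $A'\subset\F^{L'}$ be spread. Let $Y$ be a random element of $U$ with point probabilities at most $e^{s^2/4}/|U|$. For uniform permutations $\sigma$ of $L$ and $\sigma'$ of $L'$, put
\[
\alpha:=\E\, g_Y(\sigma A\otimes\F^{L'}),\qquad\alpha':=\E\, g_Y(\F^L\otimes\sigma'A').
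\]
Then $g_Y(U)\le6\alpha+2\alpha'+14$.
\end{lemma}
\begin{proof}
We start with two consequences of the definition. First, for every $\eta\ne0$,
\begin{equation}\label{eq:hash}
\P(\eta\perp\sigma'A')\le2^{-s}.
\end{equation}
Suppose that $\eta$ has $s$ disjoint pairs of unequal entries. Swapping them produces $2^s$ distinct vectors at mutual distances at most $2s$. At most one of these is orthogonal to $\sigma'A'$, and all have the same chance, which gives \eqref{eq:hash}. Otherwise, $\eta$ is constant outside fewer than $2s$ coordinates. It then has weight less than $2s$, or fewer than $2s$ zero entries, and the probability is zero.

Second, for every $B\subset L$ with $|B|\le s$ and every random element $Y'$ of $U$,
\begin{equation}\label{eq:rows}
g_{Y'}(\F^B\otimes\F^{L'})\le3\,\E\,g_{Y'}(\sigma A\otimes\F^{L'}).
\end{equation}
To see this, let $B'$ be a uniform $2s$-subset of $L$, independent of $\sigma$. Let $\varrho$ be an involution exchanging $B$ with a subset of $B'\setminus B$ and fixing everything else. The projection of $\sigma A$ on the coordinates $B\cup\varrho(B)$ is onto, so $\sigma A+\varrho\sigma A$ contains $e_i-e_{\varrho(i)}$ for each $i\in B$. Hence $\F^B\subset\sigma A+\varrho\sigma A+\F^{B'}$. Each of these three spaces is contained in a uniformly permuted copy of $A$, and \eqref{eq:sub} gives \eqref{eq:rows}.

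Now let $y_i$ be the rows of $Y$, and let $\zeta_i:=\log\big(p^{|L'|}\P(y_i\mid y_{<i})\big)$. Put $D:=g_Y(U)=\sum_i\E[\zeta_i]$ and $B:=\{i\colon\zeta_i>s/2\}$. The function $x\log x-x+1$ is non-negative, and exceeds $\frac12x\log x$ for $x\ge e^2$. Thus $\E[\zeta_i\mathbf 1_{i\in B}]\le2\E[\zeta_i]$, and $\E|B|\le4D/s$. A Bernoulli$(q)$ variable has entropy at most $q\log n+1/n$, so
\begin{equation}\label{eq:SB}
\Sh(B)\le\frac{4\log n}sD+1\le\frac D{10}+1.
\end{equation}
Also $\sum_i\zeta_i\le s^2/4$, so $|B|>s$ forces some $\zeta_i<-s^2/(4n)$. Hence $\P(|B|>s)\le ne^{-s^2/(4n)}$.

Let $V:=\F^B\otimes\F^{L'}+\F^L\otimes\sigma'A'$ and $Q:=|\F^{L'}/A'|$. We argue as in the leftover hash lemma \cite{ILL89}. Fix $y_{<i}$, and let $q$ be the conditional probability of $i\notin B$. Given this event, $y_i$ has point probabilities at most $e^{s/2}p^{-|L'|}/q$. By Parseval's identity and \eqref{eq:hash}, the collision probability of $y_i$ modulo $\sigma'A'$ is on average at most $(1+2^{-s}e^{s/2}/q)/Q$. Its entropy given $\sigma'$ is therefore at least $\log Q-2^{-s}e^{s/2}/q$. By the chain rule,
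\[
\Sh(B,\,Y\bmod V\mid\sigma')\ge\E\big[|L|-|B|\big]\log Q-n2^{-s}e^{s/2}\ge\E\log|U/V|-1.
\]
Since $\Sh(Y\mid B)\le\log|U|-D$, we deduce that $\E\,g_{Y|B}(V)\ge D-\Sh(B)-1$.

On the other hand, \eqref{eq:sub} and \eqref{eq:rows} give
\[
\E\,g_{Y|B}(V)\le3\big(\alpha+\Sh(B)\big)+\big(\alpha'+\Sh(B)\big)+1,
\]
where the last term accounts for the event $|B|>s$. Thus $D\le3\alpha+\alpha'+5\Sh(B)+2$, and \eqref{eq:SB} concludes the proof.
\end{proof}

Set $\beta_t:=p^3(\kappa_t+\kappa_{t+\tau})+(H_t-H_{t+\tau})/r^2$. By Lemma \ref{lm:comp}, a single matrix entry has averaged gain at most $Cp^3\kappa_t$ at time $t$. Hence $\bar g_t(U)\le Cn^2\beta_t$. The next lemma improves this by a power of $a$.

\begin{lemma}[Gain of a block]\label{lm:block}
If $\mu_t\le e^{s^2/8}\pi$, then $\bar g_t(U)\le Cn^2\beta_t/a^8+C$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lm:transport} with $Z$ uniform on $\F^{\mathcal I}\otimes\F^{\mathcal J}$. The right side is at most $Cr^2\beta_t$. By Markov's inequality and Lemma \ref{lm:shape}, some $\Gamma$ has at least $k:=\lceil r/2\rceil$ good indices on each side and satisfies $\bar g_t(\Gamma^{-1}Z\Gamma)\le Cr^2\beta_t$. After permuting coordinates, we obtain $A_0\subset\F^L$ and $A_0'\subset\F^{L'}$ with
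\[
\bar g_t(A_0\otimes A_0')\le Cr^2\beta_t,
\]
each spanned by $k$ vectors with disjoint supports and weights in $[w,W]$. The same bound holds for all copies obtained by permuting $L$ and $L'$.

Swap one coordinate of each of the $k$ supports of $A_0'$ with a distinct unused coordinate. The resulting copy, together with $A_0'$, spans $e_l-e_{l'}$ for $k$ disjoint pairs $\{l,l'\}$. A path through $L'$ is a union of at most $Cn/r$ matchings of size at most $k$. So $\F^{L'}$ is spanned by $Cn/r$ copies of $A_0'$ and one coordinate vector. By \eqref{eq:sub},
\[
\bar g_t(A_0\otimes\F^{L'})\le Cnr\beta_t.
\]

Next, take $\eta\in\F^L$ of weight $1\le l\le2s$, permute it uniformly, and reveal the positions of its non-zero entries one at a time. Each entry lands in one of the $k$ supports of $A_0$ that has not yet been hit with probability at least $q:=rw/(4n)$. It lands in one that has already been hit with probability at most $8sW/n\le q/4$. Let $F$ and $F'$ count these two types of events. If the permuted vector is orthogonal to $A_0$, no support is hit exactly once, so $F'\ge F$. This has probability at most
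\[
\E\,2^{F'-F}\le(1-q/2+q/4)^l\le e^{-ql/4}.
\]
Take $\lceil n/(ra^8)\rceil$ independently permuted copies of $A_0$. The probability that some such $\eta$ is orthogonal to all of them is at most $\sum_{l\ge1}(np)^le^{-a^2l/16}<1$. Adding $2s$ coordinate vectors, we obtain a spread subspace $A$ with
\[
\bar g_t(A\otimes\F^{L'})\le\lceil n/(ra^8)\rceil Cnr\beta_t+Csn\beta_t\le Cn^2\beta_t/a^8.
\]
In the same way, there is a spread $A'$ with $\bar g_t(\F^L\otimes A')\le Cn^2\beta_t/a^8$.

Finally, the gain of a subgroup of $U$ is the average of its gains conditionally on the coset $UX_t$. The cosets on which the ratio of the $\mu_t$-mass to the $\pi$-mass is below $e^{-s^2/8}$ have total $\mu_t$-mass at most $e^{-s^2/8}$, so they contribute at most $1$. Lemma \ref{lm:spread} applies on all the others. The same holds for each conjugate of $U$ by a permutation, and averaging proves the claim.
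\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:last}]
The hypothesis is preserved by the dynamics, and implies $\mu_t\le e^{s^2/8}\pi$ for all $t$. We split the entropy along groups of rows, in the spirit of the row tensorization of \cite{BH25}. For $J\subset\{1,\ldots,n\}$, let $\SL_J\subset G$ be the copy of $\SL_{|J|}(\F)$ acting on the coordinates in $J$. We claim that if $J=J'\sqcup J''$, then for every $X$,
\begin{equation}\label{eq:split}
g_X(\SL_J)\le g_X(\SL_{J'})+g_X(\SL_{J''})+g_X(\F^{J'}\otimes\F^{J''})+g_X(\F^{J''}\otimes\F^{J'})+\log(16p^2).
\end{equation}
By conditioning on a coset, we may assume that $X\in\SL_J$. Let $X'$ and $X''$ be its rows in $J'$ and $J''$. Let $P':=(\F^{J'}\otimes\F^{J''})\rtimes\SL_{J'}$, and define $P''$ symmetrically. Knowing the coset $P'X$ amounts to knowing $X''$, so $g_X(P')=\log|P'|-\Sh(X'\mid X'')$. Since $\Sh(X)\ge\Sh(X'\mid X'')+\Sh(X''\mid X')$,
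\[
g_X(\SL_J)\le g_X(P')+g_X(P'')+\log\frac{|\SL_J|}{|P'||P''|}.
\]
Now \eqref{eq:split} follows from \eqref{eq:sub} and the bounds $p^{k^2}/(4p)\le|\SL_k(\F)|\le p^{k^2}$.

Starting from $H_t=\bar g_t(G)$, halve the index set repeatedly until all parts have size at most $4a^2$. There are at most $n/a^2$ splits and at most $n/a^2$ final parts. Level $l\ge0$ produces $2^{l+1}$ abelian blocks. By Lemma \ref{lm:block} and the entrywise bound, each has averaged gain at most $Cn^2\beta_t\min(a^{-8},4^{-l})+C$. By Gaussian elimination, Lemma \ref{lm:comp} applies to each final group $\SL_J$ with $\Delta\le Ca^4p$, so $\bar g_t(\SL_J)\le Ca^{12}\beta_t$. Summing all contributions,
\[
H_t\le Cn^2\beta_t/a^4+n/a .
\]
We have $\sum_{t\ge0}\beta_t\le3p^3H_0$ and $p\le a/\log n$. Averaging over $t<T:=\lceil n^2/a\rceil$ therefore gives $H_T\le H_0/2+n/a$. After $\lceil2\log_2n\rceil$ such periods, the relative entropy is at most $3n/a$. During the next $\lceil n^2/\sqrt a\rceil$ steps, there is thus a time with $\kappa_t\le3/(n\sqrt a)$. At that time, Lemma \ref{lm:comp} gives $\TV(\mu_t,\pi)\le Ca^{-1/4}$.
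\end{proof}

\subsection{Cutoff for the transvection walk}

We assume from now on that $p\le n^\gamma$. As in \cite{PS25}, we conclude with an estimate that turns small relative entropy into fast mixing. The one used there is \cite[Lemma 7]{Sal24}, whose prefactor is the relaxation time, here of order $n$. Our results replace this prefactor with $8/\log n$.

\begin{lemma}[Mixing-time estimate]\label{lm:mix}
Fix $\eps\in(0,1)$. For $n$ large enough and every $\mu_0$,
\[
\tmix(\mu_0,\eps)\le\frac{8H(\mu_0\,|\,\pi)}{\eps\log n}+n^{2-\gamma}.
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{th:EP} with $a=\lfloor n^{1/1000}\rfloor$ and $T=1+\lfloor8H_0/(\eps\log n)\rfloor$. It provides $t<T$ with $\P(\iota_t>\theta)\le\eps/4+C/a\le\eps/2$. The law of $X_t$ given $\iota_t\le\theta$ is within $\eps/2$ of $\mu_t$, and has density at most $2e^\theta$. It satisfies the hypothesis of Lemma \ref{lm:last} with the smaller parameter $\lfloor n^{10\gamma}\rfloor$ in place of $a$. It is therefore within $\eps/2$ of $\pi$ after $\lfloor n^{2-\gamma}\rfloor$ further steps.
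\end{proof}

The last ingredient is the easy bound on the speed at which information is lost. It relies on commutation, like the counting argument of \cite{Chr14}. Put $h_+:=\log n+2\log\log n$.

\begin{lemma}[Maximal speed]\label{lm:count}
For every $\mu_0$ and every $t\le n^2$,
\[
\P\big(\iota_t\ge\iota_0-th_+-n^{7/4}\big)\ge1-n^{-1/4}.
\]
\end{lemma}
\begin{proof}
Let $k:=\lfloor n/\log n\rfloor$, and let $Q_k$ be the law of $\xi_k\cdots\xi_1$. Let $F$ be the number of these $k$ generators that share no index with any other, so that $\E[k-F]\le4k^2/n$. Permuting them does not change the product. Hence $Q_k(\xi_k\cdots\xi_1)\ge F!\,(2n^2)^{-k}$, and
\[
\Sh(Q_k)\le k\log(2n^2)-\log k!+\E[k-F]\log k\le kh_+.
\]
Cut the $t$ steps into blocks of length $k$ and a shorter remainder. The probability $\mu_t(X_t)$ is at least $\mu_0(X_0)$ times the probabilities of the products over these pieces. Thus $\iota_0-\iota_t$ is at most $3n$ plus a sum of $\lfloor t/k\rfloor$ independent variables with values in $[0,3n]$ and mean $\Sh(Q_k)$. This sum has variance at most $Cn^3\log n$, and Chebyshev's inequality applies.
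\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:init}]
The set where $\mu_t/\pi>e^n$ has $\pi$-measure at most $e^{-n}$. By Lemma \ref{lm:count}, for $t\le n^2$,
\[
\TV(\mu_t,\pi)\ge\P\big(\iota_0>th_++2n^{7/4}\big)-n^{-1/4}-e^{-n}.
\]
This is trivially true for $t>n^2$ as well, since $\iota_0\le n^2\log p$. It gives the lower bound in Theorem \ref{th:init}. It also gives the one in Theorem \ref{th:main}, because $\log|G|=n^2\log p-O(\log p)$.

For the upper bounds, suppose first that $\iota_0\in[D-1,D]$ almost surely, and let $a$ satisfy \eqref{eq:a}. Put $T:=\lfloor(D-2\theta)_+/h_+\rfloor\le n^2$. By Lemma \ref{lm:count}, $\P(\iota_t>\theta)\ge1-1/a$ for all $t<T$. Since $a\ge\log n$, Theorem \ref{th:EP} yields
\[
H_{T+\tau}\le D-T(\log n-204\log a)(1-C/a)\le C\left(\frac{D\log a}{\log n}+\theta\right).
\]
Applying Lemma \ref{lm:mix} to $\mu_{T+\tau}$, we arrive at
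\begin{equation}\label{eq:flat}
\tmix(\mu_0,\eps)\le\frac D{\log n}+\frac C{\eps\log n}\left(\frac{D\log a}{\log n}+\frac{n^2\log p}a\right)+2n^{2-\gamma}.
\end{equation}
The choice $D=\log|G|$ and $a=\lceil p\log n\rceil$ completes the proof of Theorem \ref{th:main}.

For Theorem \ref{th:init}, take $a=\lceil p\log n\max(1,n^2/t)\rceil$, which is $n^{o(1)}$. Decompose $\mu_0$ according to the value $k$ of $\lceil\iota_0\rceil$. The values $k\le-n$ have total mass at most $e^{-n}$. There are at most $n^3$ other values, so those of mass below $n^{-4}$ have total mass at most $1/n$. For each remaining $k\le(1-\delta)t\log n+1$, the conditional law has information content in an interval $[D-1,D]$ with $D\le k+4\log n$. By \eqref{eq:flat}, for fixed $\eps$ and large $n$, all these laws are within $\eps$ of $\pi$ after $t$ steps. Convexity of the total-variation distance gives
\[
\TV(\mu_t,\pi)\le\P\big(\iota_0>(1-\delta)t\log n\big)+\eps+o(1),
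\]
and $\eps$ is arbitrary.
\end{proof}

\begin{thebibliography}{AHM07}

\bibitem[Alt26]{Alt26} D. J. Altschuler. Long-range expanders: construction and cutoff. arXiv:2609.14945, 2026.

\bibitem[AHM07]{AHM07} D. Andr\'en, L. Hellstr\"om and K. Markstr\"om. On the complexity of matrix reduction over finite fields. \emph{Adv. in Appl. Math.} 39, 2007.

\bibitem[BH25]{BH25} A. Ben-Hamou. Mixing time of a matrix random walk generated by elementary transvections. Preprint, 2025.

\bibitem[BO26]{BO26} A. Ben-Hamou and S. Overgaard. Mixing time of the transvection walk on $\SL_n(\mathbb Z_p)$. arXiv:2610.25449, 2026.

\bibitem[BP18]{BP18} A. Ben-Hamou and Y. Peres. Cutoff for a stratified random walk on the hypercube. \emph{Electron. Commun. Probab.} 23, 2018.

\bibitem[BCS19]{BCS19} C. Bordenave, P. Caputo and J. Salez. Cutoff at the ``entropic time'' for sparse Markov chains. \emph{Probab. Theory Related Fields} 173, 2019.

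\bibitem[Chr14]{Chr14} D. Christofides. The asymptotic complexity of matrix reduction over finite fields. Preprint, 2014.

\bibitem[DS96]{DS96} P. Diaconis and L. Saloff-Coste. Walks on generating sets of Abelian groups. \emph{Probab. Theory Related Fields} 105, 1996.

\bibitem[ILL89]{ILL89} R. Impagliazzo, L. Levin and M. Luby. Pseudo-random generation from one-way functions. \emph{Proc. 21st STOC}, 1989.

\bibitem[KV83]{KV83} V. Kaimanovich and A. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem[Kas05]{Kas05} M. Kassabov. Kazhdan constants for $\SL_n(\mathbb Z)$. \emph{Internat. J. Algebra Comput.} 15, 2005.

\bibitem[LP16]{LP16} E. Lubetzky and Y. Peres. Cutoff on all Ramanujan graphs. \emph{Geom. Funct. Anal.} 26, 2016.

\bibitem[LS10]{LS10} E. Lubetzky and A. Sly. Cutoff phenomena for random walks on random regular graphs. \emph{Duke Math. J.} 153, 2010.

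\bibitem[Oza20]{Oza20} N. Ozawa. An entropic proof of cutoff on Ramanujan graphs. \emph{Electron. Commun. Probab.} 25, 2020.

\bibitem[PZ02]{PZ02} I. Pak and A. \.Zuk. On Kazhdan constants and mixing of random walks. \emph{Int. Math. Res. Not.}, 2002.

\bibitem[PS25]{PS25} F. Pedrotti and J. Salez. A transport approach to the cutoff phenomenon. arXiv preprint, September 2025.

\bibitem[PS26]{PS26} F. Pedrotti and J. Salez. The local product condition implies cutoff. arXiv:2607.05345, 2026.

\bibitem[PTZ20]{PTZ20} Y. Peres, R. Tanaka and A. Zhai. Cutoff for product replacement on finite groups. \emph{Probab. Theory Related Fields} 177, 2020.

\bibitem[Sal24]{Sal24} J. Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.

\end{thebibliography}
\end{document}
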